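# Almost all principally polarized abelian varieties over a finite field are supersingular

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lipnowski and Tsimerman asked how the number of principally polarized abelian varieties of dimension $g$ over a fixed prime field grows with $g$. We give an explicit asymptotic formula over $\mathbb F_p$ and $\mathbb F_{p^2}$, and we determine the number up to a factor $e^{O(g)}$ over every finite field. We also show that almost all of these varieties are supersingular and lie in one or two explicit isogeny classes.

## 1. Introduction

Fix $q=p^a$. Descriptions of abelian varieties over $\mathbb F_q$ by modules allow one to classify them one isogeny class at a time. Marseglia [Ma], for example, uses Deligne's description to compute twists and fields of definition of ordinary varieties. We study the complete list that such classifications aim to produce: how long is it, and what is a typical entry?

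Let $P(q,g)$ be the number of isomorphism classes of principally polarized abelian varieties (ppavs) of dimension $g$ over $\mathbb F_q$. For fixed $g$ and $q\to\infty$, one has $P(q,g)\sim 2q^{g(g+1)/2}$, and almost all ppavs are ordinary. Lipnowski and Tsimerman [LT] asked for the asymptotics when the field is fixed and $g\to\infty$.

**Previous results.** For prime fields, [LT] proves the following.

- There are only $e^{O(g^2)}$ unpolarized abelian varieties. Lee [Le] placed their number between $p^{(1/2+o(1))g^2}$ and $p^{(45/4+o(1))g^2}$.
- For most $p$, one has $\log P(p,g)\gg g^2\log g$. The authors expected this to be the true order of magnitude.
- For those $p$, almost every ppav has a repeated isogeny factor or a real Frobenius eigenvalue.
- For those $p$, and assuming their Conjecture 5.2, almost every ppav has an isogeny factor $E^h$ with $E$ elliptic and $h\ge0.99g$.

To my knowledge, neither the leading term of $\log P(q,g)$ nor the typical isogeny class was known for any $q$.

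**New results.** Throughout, implied constants may depend on $q$. Call $A/\mathbb F_q$ of dimension $g$ *typical* if its Frobenius endomorphism $F$ has characteristic polynomial

$$(x\pm\sqrt q)^{2g}\ \text{ for $q$ a square},\qquad (x^2-(-1)^gq)^g\ \text{ for $q$ a nonsquare}.$$

Typical varieties are supersingular. For nonsquare $q$ and even $g$, they are isogenous to powers of a simple surface. Otherwise they are isogenous to powers of an elliptic curve.

**Theorem A.** For every $q$, all but a proportion $g^{-g/2}e^{O(g)}$ of the $g$-dimensional ppavs $(A,\lambda)$ over $\mathbb F_q$ are typical and have $\operatorname{Aut}(A,\lambda)=\{\pm1\}$.

**Theorem B.** For every $q$, one has $P(q,g)=\Phi(g)e^{O(g)}$, where

$$\log\Phi(g)=\begin{cases} g^2\log\dfrac{q^{1/4}g}{\pi e^{3/2}}+\dfrac g2\log g&q\text{ a square},\\[2mm] \dfrac{g^2}2\log\dfrac{q^{1/2}g}{\pi e^{3/2}}+\dfrac g2\log g&q\text{ a nonsquare, }g\text{ even},\\[2mm] \dfrac{g^2}2\log\dfrac{q^{1/2}g}{\pi e^{3/2}}&q\text{ a nonsquare, }g\text{ odd}.\end{cases}$$

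**Theorem C.** Let $p$ be any prime. Put $D=(-1)^gp$, let $\chi$ be the quadratic character of $K=\mathbb Q(\sqrt D)$, and put $\varepsilon=\chi(2)$. Read $L(s,\chi^k)$ as $\zeta(s)$ for even $k$. As $g\to\infty$,

$$P(p,g)\sim 2c_g\prod_{k=1}^{g}\frac{|L(1-k,\chi^k)|}2\quad(g\text{ odd}),\qquad P(p,g)\sim2c_g\prod_{k=1}^{g/2}\frac{\zeta_K(1-2k)}4\quad(g\text{ even}),$$

$$P(p^2,g)\sim4\prod_{k=1}^g\frac{|\zeta(1-2k)|}2\,\bigl(p^k+(-1)^k\bigr).$$

Here $c_g=1$ unless $D\equiv1\pmod4$, in which case

$$c_g=\sum_{r=0}^g\frac{\prod_{i=g-r+1}^g(2^i-\varepsilon^i)}{\prod_{1\le i\le r/2}(1-4^{-i})}\quad(g\text{ odd}),\qquad c_{2n}=\sum_{r=0}^n2^{r^2}\,\frac{\prod_{i=n-r+1}^n(4^i-1)(4^i-\varepsilon)}{\prod_{i=1}^r(4^i-1)}.$$

These results also answer, for almost all ppavs, the polarized versions of the two problems studied in [Ma].

**Corollary D.** As $g\to\infty$, almost every ppav over $\mathbb F_q$ has exactly one nontrivial twist and descends to no proper subfield. The coarse moduli space satisfies $|\mathrm A_g(\mathbb F_q)|\sim P(q,g)/2$.

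**Method.** Section 3 proves a rough bound for the number of polarizations on an arbitrary variety, which takes the place of the conjecture in [LT]. Sections 4 and 5 count the largest isogeny classes precisely, using a recursion that treats Tate and Dieudonné modules alike. Section 6 combines the two estimates by an induction based on gluing and twisting.

## 2. Standard facts

Varieties and morphisms are defined over $\mathbb F_q$. We write $\operatorname{Tr}$ for the trace on the Tate module and $\dagger$ for a Rosati involution or an adjoint.

**2.1. Endomorphisms** [Wa, WM]. Let $A_i$ be the isotypic components of $A$, of dimensions $g_i$. Put $K_i=\mathbb Q(F|A_i)$ and $n_i=[K_i:\mathbb Q]$. Each $K_i$ is a CM field or $\mathbb Q(\sqrt q)$. The algebra $E_i=\operatorname{End}^0(A_i)$ is central simple over $K_i$, of degree $2g_i/n_i$ and of index dividing $2a$. It is ramified at all real places. In particular,

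$$N(A):=\dim_{\mathbb Q}\operatorname{End}^0(A)=\sum_i4g_i^2/n_i.$$

**2.2. Lattices** [WM]. Let $M_\ell(A)$ be the Tate module with its Frobenius action if $\ell\ne p$, and the covariant Dieudonné module if $\ell=p$. It has $\mathbb Z_\ell$-rank at most $2ag$, and $V_\ell(A)=M_\ell(A)\otimes\mathbb Q$ is semisimple. We have

$$\operatorname{Hom}(A,B)\otimes\mathbb Z_\ell=\operatorname{Hom}(M_\ell(A),M_\ell(B)).$$

Varieties with a quasi-isogeny to $A$ correspond to families of stable lattices in the $V_\ell(A)$, almost all equal to $M_\ell(A)$.

A polarization gives a nondegenerate alternating $\mathbb Q_\ell$-valued form on $V_\ell(A)$. At $p$ we compose the usual pairing with the trace to $\mathbb Q_p$, so that the two Dieudonné operators are adjoint. The polarization transfers to a quasi-isogenous variety exactly when all its lattices are *integral*, meaning $L\subset L^\vee$. It is principal exactly when they are all self-dual.

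Counting subgroups and homomorphisms of abelian groups gives two bounds. There are at most $n^{O(g)}$ isogenies of degree $n$ from or to $A$, up to isomorphism. Also $|\operatorname{Hom}(H,A)|\le n^{O(g)}$ for a finite commutative group scheme $H$ of order $n$.

**2.3. Milne's formula** [Mi]. Let $\alpha_i$ and $\beta_j$ be the Frobenius eigenvalues of $A$ and $B$, with multiplicity. Let $(x_i)$ and $(y_j)$ be bases of $\operatorname{Hom}(A,B)$ and $\operatorname{Hom}(B,A)$. Then

$$|\operatorname{Ext}^1(A,B)|\cdot|\det\operatorname{Tr}(y_jx_i)|=\Delta(A,B):=q^{\dim A\dim B}\prod_{\alpha_i\ne\beta_j}|1-\alpha_i/\beta_j|.\tag{1}$$

Both factors on the left are positive integers, and $\Delta(A,B)\le(16q)^{\dim A\dim B}$.

**2.4. Automorphisms and twists.** The finite group $\operatorname{Aut}(A,\lambda)$ has a faithful representation of dimension $2g$ with rational character. By the Minkowski–Schur bound [Se], its Sylow $r$-subgroup has order at most $r^{2gr/(r-1)^2}\le16^g$, and is trivial for $r>2g+1$. Thus $|\operatorname{Aut}(A,\lambda)|=e^{O(g^2)}$.

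Each $u\in\operatorname{Aut}(A,\lambda)$ defines a twist $(A,\lambda)_u$ with Frobenius $uF$; compare [Ma, §7]. The twist depends only on the conjugacy class of $u$. The element $u$ is also an automorphism of the twist, and twisting by $u^{-1}$ recovers $(A,\lambda)$.

## 3. A rough bound for all isogeny classes

We first extend the unpolarized bound of [LT] to every $q$. The idea of counting over a polynomial ring comes from [LT], where it is credited to Yun.

**Lemma 3.1.** The module $\mathcal M=\mathbb Z_\ell[x]^r$ has at most $\ell^{4rk}$ submodules of index $\ell^k$.

*Proof.* Let $L$ have index $\ell^k>1$, and put $L'=\{v\in\mathcal M:\ell v\in L\}$. Then $[L':L]=\ell^j$ with $j\ge1$. The image $\bar L$ of $L$ in $\mathbb F_\ell[x]^r$ also has index $\ell^j$. By Hermite normal form, there are at most $r^j\ell^{rj}$ choices for $\bar L$.

Since $L\cap\ell\mathcal M=\ell L'$, the module $L$ is generated by $\ell L'$ and by lifts to $L'$ of the $r$ basis vectors of $\bar L$. Modulo $\ell L'$, each lift has at most $[L'\cap\ell\mathcal M:\ell L']=|(\mathcal M/L')[\ell]|\le\ell^j$ choices. So $L'$ and $j$ leave at most $\ell^{3rj}$ choices for $L$. Induction gives the bound $2^k\ell^{3rk}$. ∎

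**Proposition 3.2.** There are $e^{O(g^2)}$ abelian varieties of dimension $g$ over $\mathbb F_q$.

*Proof.* The coefficients of a characteristic polynomial are at most $(4q)^g$ in absolute value, so there are $e^{O(g^2)}$ isogeny classes. Every variety is an iterated extension of simple ones, and (1) bounds the number of extensions. It therefore suffices to bound the isogeny class of a simple variety $A_0$.

Put $E=\operatorname{End}^0(A_0)$ and $N=\dim E$, so that $2g\le N\le4g^2$. Give $E_{\mathbb R}$ the norm $|x|^2=\operatorname{Tr}(x^\dagger x)$. For $A$ isogenous to $A_0$, a quasi-isogeny identifies $\operatorname{Hom}(A_0,A)$ and $\operatorname{Hom}(A,A_0)$ with lattices in $E$. By (1), the product of their covolumes is at most $(16q)^{g^2}$. Minkowski's theorem gives nonzero elements $x,y$ of these lattices with $|x||y|\le N(16q)^{g^2/N}$. Hence

$$\deg(yx)\le(|x||y|)^{2g}=e^{O(g^2)}.$$

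So $A$ is given by sublattices of the $M_\ell(A_0)$ of total index $e^{O(g^2)}$.

Let $h$ be the minimal polynomial of $F$, let $K=\mathbb Q(F)$, and put $\delta=h'(F)$. Then $\delta\mathcal O_K\subset\mathbb Z[F]$ and $|N_{K/\mathbb Q}\delta|=e^{O(g^2)}$. The module $\mathcal O_KM_\ell(A_0)$ is free over $\mathcal O_{K,\ell}$, of some rank $r\le2a^2$. In a basis,

$$\delta\mathcal O_{K,\ell}^r\subset M_\ell(A_0)\subset\delta^{-1}\mathbb Z_\ell[F]^r.$$

The right side is a quotient of $\mathbb Z_\ell[x]^r$. Thus $A$ is determined by submodules of the $\mathbb Z_\ell[x]^r$ of total index $e^{O(g^2)}$. Apply Lemma 3.1. ∎

**Proposition 3.3.** Up to $\operatorname{Aut}(A)$, a variety $A$ of dimension $g$ has at most

$$g^{15N(A)/32}\,e^{O(g^2)}\,d^{O(g)}$$

polarizations of degree $d$.

What matters later is that $15/32<1/2$.

*Proof.* Call a quantity *small* if it is at most $e^{O(g^2)}d^{O(g)}$. Write $N=N(A)$ and $E=\operatorname{End}^0(A)=\prod E_i$.

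By §2.2 we may fix the kernel $H$ of the polarization. Let $\mathcal P$ be the set of polarizations with kernel $H$. Fix $\lambda_0\in\mathcal P$, and measure volumes in $E_{\mathbb R}$ with its Rosati norm. The order

$$O=\{u\in\operatorname{End}A:uH\subset H\}$$

has index at most $|\operatorname{Hom}(H,A^\vee)|$ in $\operatorname{End}A$. By (1), its covolume is small. We bound the number of $O^\times$-orbits on $\mathcal P$.

*Step 1: few polarizations are close together.* For $\lambda,\mu\in\mathcal P$ we have $\mu=v\lambda$ with $v\in\operatorname{Aut}A^\vee$. Dualizing gives $\lambda^{-1}\mu\in\operatorname{Aut}A$. The $\lambda$-symmetric endomorphisms, with the form $\operatorname{Tr}(xy)$, make up a positive definite integral lattice of rank at most $4g^2$. An integral lattice of rank $n$ has at most $2^{n+2k}$ vectors of squared length at most $k$ [RS, Theorem 1.1]. So, for each $\lambda$,

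$$\#\{\mu\in\mathcal P:\operatorname{Tr}((\lambda^{-1}\mu)^2)\le2^{17}g^2\}=e^{O(g^2)}.\tag{2}$$

*Step 2: a test region.* Write $E_{\mathbb R}$ as a product of at most $g$ matrix algebras over $\mathbb C$ or $\mathbb H$, with $\dagger$ the conjugate transpose. Let $\|\cdot\|$ be the operator norm. Let $\nu_i(y)$ be the absolute determinant of multiplication by $y$ on $E_{i,\mathbb R}$.

Divide each matrix into $2\times2$ blocks of sizes as equal as possible. Let $\mathfrak n$ be the strictly upper block triangular part and $\mathfrak p$ the lower block triangular part. Then $\dim\mathfrak n\ge N/4-g$. Define the open set

$$\Omega=\{(1+b)(1+n):b\in\mathfrak p,\ n\in\mathfrak n,\ \|b\|<\tfrac12,\ \|n\|<g^{1/8}\}.$$

For $y\in\Omega$ we have $\|y^{\pm1}\|\le4g^{1/8}$ and $\nu_i(y)\le2^{\dim E_i}$.

The parametrization of $\Omega$ is injective, with Jacobian at least $2^{-N}$. A matrix of size at most $g$ with independent bounded centered entries has norm $O(\sqrt g)$ with probability at least $1/2$. So the unit balls of $\mathfrak p$ and $\mathfrak n$ have volumes with product at least $g^{-N/2}e^{-O(g^2)}$. Therefore

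$$\operatorname{vol}\Omega\ge g^{-N/2+N/32}e^{-O(g^2)}.\tag{3}$$

*Step 3: double counting.* Take $t$ pairwise inequivalent elements of $\mathcal P$. For each such $\lambda$, let $x_\lambda\in E_{\mathbb R}$ be the positive square root of the unit $\lambda_0^{-1}\lambda$. Then $\nu_i(x_\lambda)=1$. As $T\to\infty$, the number of pairs $(\lambda,z)$ with $z\in O\cap T\Omega x_\lambda$ is at least

$$(1+o(1))\,tT^N\operatorname{vol}\Omega/\operatorname{covol}O.$$

Map each pair to the coset $zO^\times$. Suppose that $z=Tyx_\lambda$, $z'=Ty'x_\mu$ and $z=z'u$ with $u\in O^\times$. Then $\lambda^{-1}u^*\mu$ is conjugate to $v^\dagger v$, where $v=y'^{-1}y$ has norm at most $16g^{1/4}$. Given $\lambda$, (2) leaves $e^{O(g^2)}$ choices for $u^*\mu$. This polarization determines $\mu$, and determines $u$ up to $\operatorname{Aut}(A,\mu)$. So the fibres of our map have size $e^{O(g^2)}$.

By (3), it remains to show that the number of cosets $zO^\times$ with $z\in O$ and $0<\nu_i(z)\le(2T)^{\dim E_i}$ is eventually at most a small multiple of $T^N$.

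*Step 4: counting cosets.* Choose a maximal order $\mathcal O=\prod\mathcal O_i\supset O$. The index $f=[\mathcal O:O]$ is at most $\operatorname{covol}O$, so it is small. The ring $O_\ell$ contains at most $2g$ nonzero orthogonal idempotents. Reducing modulo its radical shows that its units have density at least $(1-1/\ell)^{2g}$. Hence

$$[\mathcal O^\times:O^\times]\le\prod_{\ell\mid f}[\mathcal O_\ell^\times:O_\ell^\times]\le f\prod_{\ell\mid f}(1-1/\ell)^{-2g}\le f(1+\log_2f)^{2g},$$

which is small. So it suffices to count the right ideals $z\mathcal O$.

Let $m$ be the degree of $E_i$ over $K_i$. By Hey's formula [De, Ch. VII], the right ideal zeta function of $\mathcal O_i$ is $\prod_{j=0}^{m-1}\zeta_{K_i}(ms-j)$ with some Euler factors removed. The number of right ideals of index at most $X$ is therefore at most $(3^{n_i}\rho_i+o(1))X$, where $\rho_i$ is the residue of $\zeta_{K_i}$ at $1$. Louboutin's bound [Lo] implies $\rho_i\le|\operatorname{disc}K_i|^{1/2}$. Finally, $|\operatorname{disc}K_i|\le(2\sqrt q)^{n_i^2}$. Multiplying over $i$ gives $e^{O(g^2)}T^N$. ∎

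## 4. Local masses

Put $\kappa=1$ if $q$ is a square, and $\kappa=1/2$ otherwise. Call $A$ *pure* if $\mathbb Q[F]$ is a field of degree $1/\kappa$, the least possible degree. Up to isogeny, there are finitely many pure simple varieties.

In this section we fix a pure simple $B$ and a prime $\ell$, possibly $2$ or $p$. All constants may depend on $B$ and $\ell$. The symbol $\asymp$ means equality up to factors bounded above and below by such constants.

Let $W=V_\ell(B)$. Let $\Lambda$ be the image in $\operatorname{End}_{\mathbb Q_\ell}W$ of $\mathbb Z_\ell[F]$, or of the Dieudonné ring if $\ell=p$. It is an order with an involution $*$ in a semisimple algebra. Lattices and maps are $\Lambda$-linear unless stated otherwise.

A *space of rank $m$* is a module $V\cong W^m$ with a nondegenerate alternating form satisfying $\langle bx,y\rangle=\langle x,b^*y\rangle$ for $b\in\Lambda$. Spaces correspond to hermitian forms over $\operatorname{End}^0(B)\otimes\mathbb Q_\ell$. By their classification [Sc, Ch. 10], there are at most two spaces of each rank, and each space of rank at least $3$ contains an isotropic copy of $W$.

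Let $G$ be the isometry group of $V$. Normalize its Haar measure by the form $\frac12\operatorname{Tr}(xy)$ on its Lie algebra: a $\mathbb Z_\ell$-lattice with Gram determinant $\delta$ has volume $|\delta|_\ell^{1/2}$. At $p$, the trace is taken over the fraction field of the Witt vectors.

For a $G$-set $X$ with compact open stabilizers, put

$$\mu(G,X)=\sum_{x\in G\backslash X}\operatorname{vol}(G_x)^{-1}.$$

We use the same notation for other unimodular groups. Suppose that $X\to\bar X$ is equivariant for a quotient $G\to\bar G=G/G_1$, that $\bar X$ has compact open stabilizers, and that the measures are compatible. Splitting orbits gives

$$\mu(G,X)=\sum_{\bar x\in\bar G\backslash\bar X}\frac{\mu(G_1,X_{\bar x})}{\operatorname{vol}\bar G_{\bar x}}.\tag{4}$$

Call a lattice *maximal* if it is maximal among integral lattices.

**Proposition 4.1.** Let $V$ have rank $m$. Let $X$ be the set of its maximal lattices, or the set of its self-dual lattices if that set is nonempty. Then

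$$\mu(G,X)=|\Delta(B,B)|_\ell^{-m^2/4}\,e^{O(m)}.$$

We need two lemmas.

**Lemma 4.2.** Let $Y$ be a compact abelian group and $C$ a finite abelian group. Let $Q:Y\to C$ be continuous, with $b(x,y)=Q(x+y)-Q(x)-Q(y)$ biadditive. Then $Q^{-1}(0)$ has density at least a positive constant depending only on $|C|$.

*Proof.* Put $n=2|C|$. By Ramsey's theorem, there is a $k$ depending only on $|C|$ with the following property. Among any $y_1,\dots,y_k$, there are $n$ terms on which $Q$ has a constant value $u$, and on whose pairs $b$ has a constant value $v$. On the sum of these terms, $Q$ equals $nu+\binom n2v=0$.

Choose the $y_i$ independently and uniformly. Each nonempty subset sum is uniform, so the density is at least $2^{-k}$. ∎

**Lemma 4.3.** There is a constant $c$ such that every surjection of lattices $f:L\to M$ admits a map $\sigma:M\to L$ with $f\sigma=\ell^c$. Thus $\ell^c$ kills $\operatorname{Ext}^1_\Lambda$ between lattices.

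*Proof.* Choose a maximal order $\Lambda^+\supset\Lambda$ and $c$ with $\ell^c\Lambda^+\subset\Lambda$. The surjection $\Lambda^+L\to\Lambda^+M$ splits, because $\Lambda^+$ is hereditary. Multiply a section by $\ell^c$. ∎

*Proof of Proposition 4.1.* If $L$ is integral and $L^\vee/L$ has exponent $\ell^j$ with $j\ge2$, then $L+\ell^{j-1}L^\vee$ is integral. So $\ell$ kills $L^\vee/L$ for maximal $L$. By the Jordan–Zassenhaus theorem, $V$ contains finitely many isomorphism classes of lattices. On each, the integral forms with a given value of $|L^\vee/L|$ make up a compact set with open orbits under module automorphisms. Hence $G\backslash X$ is finite. This settles $m\le2$.

For $m\ge3$, write $V=W\oplus V'\oplus W^*$, with $W\oplus W^*$ hyperbolic and orthogonal to $V'$. Define $G'$ and $X'$ for $V'$ as for $V$. We will prove

$$\mu(G,X)\asymp|\Delta(B,B)|_\ell^{-(m-2)}\,\mu(G',X').\tag{5}$$

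Iterating (5) proves the proposition.

*Step 1: reducing lattices.* Let $L$ be integral, with

$$L\cap W=L^\vee\cap W=:M.\tag{6}$$

Every maximal lattice satisfies (6), since $L+(L^\vee\cap W)$ is integral. By duality, both $L$ and $L^\vee$ project onto $M^\vee\subset W^*$.

Let $L'$ be the image of $L\cap W^\perp$ in $V'$. Its dual is the image of $L^\vee\cap W^\perp$. Thus

$$L'^\vee/L'\cong(L^\vee\cap W^\perp)/(L\cap W^\perp)\cong L^\vee/L,$$

compatibly with the $\mathbb Q_\ell/\mathbb Z_\ell$-valued forms. A lattice is maximal exactly when this module has no nonzero isotropic submodule. So $L\in X$ if and only if $L'\in X'$. By induction, $|L^\vee/L|$ is bounded independently of $m$ for $L\in X$.

Write $X(M,L')$ for the set of $L\in X$ with given $M$ and $L'$.

*Step 2: measures.* For $\phi\in\operatorname{Hom}(W,V)$, let $Q(\phi)$ be the pullback of the form to $W$. Let $\mathcal Y$ be the set of injective $\phi$ with $Q(\phi)=0$. By Witt's theorem, $\mathcal Y=G/H$ with $H=G'\ltimes U$. The unipotent group $U$ is an extension of $\operatorname{Hom}(V',W)$ by

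$$U_0=\{1+z:z\in\operatorname{Hom}(W^*,W),\ z+z^\dagger=0\}.$$

Give $\operatorname{Hom}(V',W)$ and $\operatorname{Hom}(W,V')$ measures that are dual under $\operatorname{Tr}(xy)$. Give fixed measures to all groups involving only $W$ and $W^*$. Give $\mathcal Y$ the fibre measure of the map $Q$, which is $G$-invariant.

The Lie algebra of $G$ is the orthogonal sum of three parts: the Lie algebra of $G'$, a part independent of $m$, and $\operatorname{Hom}(V',W)\oplus\operatorname{Hom}(W,V')$. On the last part, our form is hyperbolic with pairing $\operatorname{Tr}(xy)$. So the fibre measure and the quotient measure on $G/H$ differ by a constant independent of $V$.

*Step 3: isotropic embeddings.* For a lattice $M\subset W$ and $L\in X$, put $\mathcal Y(M,L)=\{\phi\in\mathcal Y:\phi^{-1}L=M\}$. Let $M$ range over a fixed finite set of representatives of the isomorphism classes of lattices in $W$. We claim that

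$$\operatorname{vol}\mathcal Y(M,L)\asymp\operatorname{vol}\operatorname{Hom}(M,L)\quad\text{whenever }\mathcal Y(M,L)\ne\emptyset.\tag{7}$$

Let $S$ be the set of $\phi\in\operatorname{Hom}(M,L)$ for which $\phi^\dagger:L\to M^\vee$ is onto. It is a union of cosets modulo $\ell$. By (6), $\mathcal Y(M,L)=S\cap Q^{-1}(0)$.

Let $\mathcal H$ be the lattice of integral alternating forms on $M$ compatible with $*$. By Lemma 4.3, the derivative of $Q$ at any point of $S$ has image containing $2\ell^c\mathcal H$. By Hensel's lemma, the pushforward under $Q$ of the measure on $S$ has constant density on cosets of $\ell^k\mathcal H$, where $k=2c+3$. Hence

$$\operatorname{vol}\mathcal Y(M,L)=\frac{\operatorname{vol}\{\phi\in S:Q(\phi)\in\ell^k\mathcal H\}}{\operatorname{vol}(\ell^k\mathcal H)}.$$

This gives the upper bound in (7).

For the lower bound, take $\phi\in\mathcal Y(M,L)$ and a $\mathbb Z_\ell$-linear section $\sigma$ of $\phi^\dagger$. Apply Lemma 4.2 on $\operatorname{Hom}(M,L)$ to

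$$\psi\mapsto\bigl(Q(\phi+\psi)\bmod\ell^k,\ \psi^\dagger\sigma\bmod\ell\bigr).$$

The target has bounded order, and vanishing of the second coordinate implies $\phi+\psi\in S$. This proves (7).

For $L\in X(M,L')$, the group $\operatorname{Hom}(M,L)$ has a filtration with three graded pieces: $\operatorname{End}M$, a subgroup of $\operatorname{Hom}(M,L')$ of index at most $|\operatorname{Ext}^1_\Lambda(M,M)|$, and a subgroup of $\operatorname{Hom}(M,M^\vee)$ of bounded index by Lemma 4.3. So $\operatorname{vol}\operatorname{Hom}(M,L)\asymp\operatorname{vol}\operatorname{Hom}(M,L')$.

Each $L\in X$ has $\mathcal Y(M,L)\ne\emptyset$ for at least one $M$. The $G_L$-orbits on $\mathcal Y(M,L)$ correspond to the $H$-orbits of lattices $\tilde L\in G\cdot L$ with $\tilde L\cap W=M$. Up to the constant of Step 2, such an orbit has volume $\operatorname{vol}G_L/\operatorname{vol}H_{\tilde L}$. Summing, and using (7) and (4), gives

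$$\mu(G,X)\asymp\sum_M\ \sum_{L'\in G'\backslash X'}\frac{\mu(U,X(M,L'))}{\operatorname{vol}G'_{L'}\cdot\operatorname{vol}\operatorname{Hom}(M,L')}.\tag{8}$$

*Step 4: the fibres.* Put

$$\mathcal E=\operatorname{Ext}^1_\Lambda(L'^\vee,M)=\operatorname{Hom}(L'^\vee,W/M)/\operatorname{Hom}(V',W).$$

We claim that

$$\mu(U,X(M,L'))\asymp|\mathcal E|/\operatorname{vol}\operatorname{Hom}(L'^\vee,M).\tag{9}$$

For $L\in X(M,L')$, the lattice $L^\vee\cap W^\perp$ is the graph of a map $\xi:L'^\vee\to W/M$. This map determines $L\cap W^\perp$ and, by duality, $L+W$. Each nonempty fibre of $L\mapsto\xi$ is therefore a torsor under

$$T=\{\eta\in\operatorname{Hom}(M^\vee,W/M):\langle\eta u,v\rangle+\langle u,\eta v\rangle=0\text{ in }\mathbb Q_\ell/\mathbb Z_\ell\text{ for all }u,v\}.$$

The map $U_0\to T$ has compact open kernel. Its cokernel is killed by $2\ell^c$, and so is finite. Thus each nonempty fibre has a finite positive $U_0$-mass depending only on $M$.

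The quotient $U/U_0$ acts on the maps $\xi$ by translation, with stabilizer $\operatorname{Hom}(L'^\vee,M)$. By (4), it remains to show that the classes in $\mathcal E$ with nonempty fibre have density bounded below.

Let $Y$ be the compact group of $\mathbb Z_\ell$-linear maps $x:L'^\vee\to\ell^{-c}M$ that are $\Lambda$-linear modulo $M$. It surjects onto $\mathcal E$, because $\ell^c\mathcal E=0$. For $x\in Y$ put

$$\theta=x-x^\dagger,\qquad L_0=M\oplus L'\oplus M^\vee.$$

Then $\theta^3=0$ and $\exp\theta$ is an isometry. If $(\exp\theta)L_0$ is $\Lambda$-stable, it belongs to $X(M,L')$ and has $\xi=x\bmod M$. For $b\in\Lambda$,

$$e^{-\theta}be^{\theta}=b+[b,\theta]+\tfrac12[[b,\theta],\theta].$$

The first two terms preserve $L_0$, by the definition of $Y$ and by duality. The last term is quadratic in $x$ and lies in $\frac12\ell^{-2c}\operatorname{Hom}_{\mathbb Z_\ell}(M^\vee,M)$.

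Let $b$ run over a $\mathbb Z_\ell$-basis of $\Lambda$. Stability is then the vanishing of a quadratic map from $Y$ to a group of bounded order. Lemma 4.2 proves (9).

*Step 5: conclusion.* Realize $L'^\vee$ and $M$ as $M_\ell(A')$ and $M_\ell(B')$, with $A'$ isogenous to $B^{m-2}$ and $B'$ isogenous to $B$. The Kummer sequence gives

$$\operatorname{Ext}^1(A',B')[\ell^n]=\operatorname{coker}\bigl(\operatorname{Hom}(A',B')\to\operatorname{Hom}(A'[\ell^n],B')\bigr).$$

With §2.2, this identifies $\mathcal E$ with the $\ell$-part of $\operatorname{Ext}^1(A',B')$. Since our measures are dual, the $\ell$-part of (1) reads

$$\frac{|\mathcal E|}{\operatorname{vol}\operatorname{Hom}(L'^\vee,M)\cdot\operatorname{vol}\operatorname{Hom}(M,L'^\vee)}=|\Delta(B,B)|_\ell^{-(m-2)}.$$

By Step 1, $\operatorname{Hom}(M,L')$ has bounded index in $\operatorname{Hom}(M,L'^\vee)$. So (8) and (9) give (5). ∎

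## 5. Pure isogeny classes

Fix a sufficiently large constant $s=s(q)\ge2$. For a set $\mathcal S$ of isomorphism classes of polarized varieties of dimension $g$ and arbitrary degree, define its *weight* and *mass* by

$$w(\mathcal S)=\sum_{(A,\lambda)\in\mathcal S}(\deg\lambda)^{-sg},\qquad\operatorname{mass}(\mathcal S)=\sum_{(A,\lambda)\in\mathcal S}\frac{(\deg\lambda)^{-sg}}{|\operatorname{Aut}(A,\lambda)|}.$$

For ppavs these are the cardinality and the usual mass.

**Proposition 5.1.** In dimension $g$:

1. The pure polarized varieties have mass at most $\Phi(g)e^{O(g)}$.
2. Those that are pure but not typical have mass at most $\Phi(g)g^{-g/2}e^{O(g)}$.
3. The typical ppavs have mass at least $\Phi(g)e^{-O(g)}$.

*Proof.* Fix a pure isogeny class, that of $B^m$. Divide its polarized members into *polarized isogeny classes*, using quasi-isogenies that preserve the polarization exactly. By the Hasse principle for hermitian forms [Sc, Ch. 10], such a class is determined by its spaces $V_\ell$.

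Let $G$ be the $\mathbb Q$-group $\{u\in\operatorname{End}^0(A):u^\dagger u=1\}$. There are three cases, where $\mathrm{Sp}(n)$ denotes the compact symplectic group of rank $n$.

| Frobenius | $G(\mathbb R)$ | $\Delta(A,A)=\Delta(B,B)^{m^2}$ |
|---|---|---|
| $F=\pm\sqrt q\in\mathbb Z$ | $\mathrm{Sp}(g)$ | $q^{g^2}$ |
| $F^2=q$, $q$ a nonsquare | $\mathrm{Sp}(g/2)^2$ | $(4q)^{g^2}$ |
| $F^2-tF+q=0$, $q$ a nonsquare | $\mathrm U(g)$ | $(4q-t^2)^{g^2}$ |

The second case occurs only for even $g$.

Normalize measures at all places by $\frac12\operatorname{Tr}(xy)$. By the product formula, their product is Tamagawa measure. The Tamagawa number $\tau(G)$ is $1$ in the first two cases and $2$ in the third [We, Ko]. By §2.2, the members of one polarized isogeny class with lattices in prescribed $G(\mathbb Q_\ell)$-stable sets $X_\ell$ satisfy

$$\sum\frac1{|\operatorname{Aut}(A,\lambda)|}=\frac{\tau(G)}{\operatorname{vol}G(\mathbb R)}\prod_\ell\mu(G(\mathbb Q_\ell),X_\ell).\tag{10}$$

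Call $\ell$ *good* if $\ell\nmid2p\Delta(B,B)$. At a good prime, $\Lambda$ is étale over $\mathbb Z_\ell$, and the maximal lattices form one orbit.

If that orbit is self-dual, its factor in (10) is $\ell^{\dim G}/|G(\mathbb F_\ell)|$. The product of these values over good primes is a partial Euler product of $\prod_k\zeta_{\mathbb Q(F)}(2k)$ or of $\prod_kL(k,\chi^k)$, where $\chi$ is the character of $\mathbb Q(F)$. It is bounded above and below independently of $g$.

If the orbit is not self-dual, we are in the unitary case, $\ell$ is inert, and the lattice has Gram matrix $\operatorname{diag}(1,\dots,1,\ell)$. Its stabilizer is smooth, with reductive quotient $\mathrm U_{g-1}\times\mathrm U_1$ and Lie lattice of volume $\ell^{1-g}$. The factor in (10) is then at most $\ell^g$ times the self-dual value, while the weight acquires a factor $\ell^{-2sg}$. Summing over all sets of such primes costs at most $\prod_\ell(1+\ell^{g-2sg})=O(1)$.

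At the finitely many other primes, apply Proposition 4.1. We find that the polarized varieties whose lattices are all maximal have mass at most

$$\frac{\Delta(A,A)^{1/4}}{\operatorname{vol}G(\mathbb R)}\,e^{O(g)}.\tag{11}$$

Every polarized variety is a pullback of one of these under an isogeny, say of degree $n$. The automorphisms of the isogeny embed in those of its source. So including all polarized varieties multiplies the bound by at most $\sum_nn^{O(g)-2sg}=O(1)$.

If the isogeny class contains a ppav, the self-dual case of Proposition 4.1 gives a lower bound of the form (11) for the mass of its ppavs. Each typical class does contain one. Take a power of an elliptic curve of trace $\pm2\sqrt q$ or $0$, or a power of the Weil restriction of an elliptic curve over $\mathbb F_{q^2}$ with Frobenius $q$. These curves exist by [Wa].

Finally, the usual fibrations over spheres give

$$\operatorname{vol}\mathrm U(n)=\prod_{k=1}^n\frac{(2\pi)^k}{(k-1)!},\qquad\operatorname{vol}\mathrm{Sp}(n)=\prod_{k=1}^n\frac{(2\pi)^{2k}}{2(2k-1)!}.$$

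By Stirling's formula,

$$-\log\operatorname{vol}\mathrm U(n)=\frac{n^2}2\log\frac n{2\pi e^{3/2}}+O(n),$$

$$-\log\operatorname{vol}\mathrm{Sp}(n)=n^2\log\frac n{\pi e^{3/2}}+\frac n2\log n+O(n).$$

So (11) is $\Phi(g)e^{O(g)}$ for the typical classes. A unitary class with $t\ne0$ is smaller by at least the factor $(1-t^2/4q)^{g^2/4}$. For even $g$, the class with $t=0$ is smaller by the factor $g^{-g/2}$. ∎

## 6. Proofs of Theorems A and B

Let $w_g$ be the weight of all polarized varieties of dimension $g$. It is finite by Propositions 3.2 and 3.3, since $s$ is large.

Call $(A,\lambda)$ *split* if it contains $\lambda$-orthogonal abelian subvarieties $A_1,A_2$ of dimensions $g-k$ and $k$, where $1\le k\le g/2$, such that the group scheme $A_1\cap A_2$ has order at most $(4q)^{2k}$. Let $\Sigma_g$ be the weight of the split varieties.

**Lemma 6.1 (gluing).** $\displaystyle\Sigma_g\le\sum_{1\le k\le g/2}e^{O(gk)}w_kw_{g-k}$.

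*Proof.* Let $\lambda_i$ be the restriction of $\lambda$ to $A_i$. The pair $(A,\lambda)$ is determined by the $(A_i,\lambda_i)$ and the kernel $H$ of $A_1\times A_2\to A$. By §2.2 there are $e^{O(gk)}$ choices for $H$. Since $\deg\lambda_1\deg\lambda_2=|H|^2\deg\lambda$, we have

$$(\deg\lambda)^{-sg}\le e^{O(gk)}(\deg\lambda_1)^{-s(g-k)}(\deg\lambda_2)^{-sk}.\qquad∎$$

**Lemma 6.2 (twisting).** Suppose that each member of $\mathcal S$ has an automorphism of prime power order whose twist lies in $\mathcal T$. Then $w(\mathcal S)\le e^{O(g)}w(\mathcal T)$.

*Proof.* Twisting preserves the degree. The original variety is determined by its twist together with a conjugacy class of elements of prime power order in the automorphism group of the twist. By Sylow's theorem and §2.4, there are at most $(2g+1)16^g$ such classes. ∎

**Varieties that are not pure.** Suppose that $A$ is not pure but has a pure isotypic component $A_1$ of dimension $g-k>g/2$. Let $h$ be the minimal polynomial of $F$ on $A_1$, and let $A_2$ be the sum of the other components. Then $A_1$ and $A_2$ are orthogonal, and $h(F)$ kills $A_1\cap A_2$. On $A_2$, the map $h(F)$ is an isogeny of degree at most $(2\sqrt q)^{4k}$. So $(A,\lambda)$ is split.

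Otherwise every pure component has $g_i\le g/2$. Every other component has $n_i\ge2/\kappa$, by §2.1. In both cases $4g_i^2/n_i\le2\kappa gg_i$, so $N(A)\le2\kappa g^2$. By Propositions 3.2 and 3.3, these varieties have weight at most $g^{15\kappa g^2/16}e^{O(g^2)}$.

Put $R_g=\Phi(g)g^{-g/2}$. Since $\Phi(g)=g^{\kappa g^2}e^{O(g^2)}$, we obtain

$$w(\text{not pure})\le\Sigma_g+O(R_g).\tag{12}$$

**Pure varieties.** Suppose that a pure $(A,\lambda)$ has an automorphism $u$ of prime order $r\ge5$. Some eigenvalue of $uF$ divided by an eigenvalue of $F$ is a primitive $r$th root of unity. Such a root of unity does not lie in a compositum of quadratic fields. So the twist by $u$ is not pure, and Lemma 6.2 applies.

If there is no such $u$, then $|\operatorname{Aut}(A,\lambda)|\le16^{2g}$ by §2.4. Hence every set $\mathcal S$ of pure varieties satisfies

$$w(\mathcal S)\le e^{O(g)}\bigl(\operatorname{mass}(\mathcal S)+\Sigma_g+R_g\bigr).\tag{13}$$

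Combining (12), (13) and Proposition 5.1 gives a constant $C_0$ with

$$w_g\le e^{C_0g}\bigl(\Phi(g)+\Sigma_g\bigr).\tag{14}$$

**The induction.** For $1\le k\le g/2$, the definition of $\Phi$ gives

$$\Phi(k)\Phi(g-k)\le\Phi(g)\,g^{-k(g-k)+g/2}\,e^{O(gk)}.$$

The exponent of $g$ is $1-g/2$ for $k=1$, and at most $-kg/4$ for $k\ge2$.

Suppose that $w_j\le e^{Cj}\Phi(j)$ for all $j<g$. Lemma 6.1 and a geometric series give

$$\Sigma_g\le e^{Cg}e^{C_1g}R_g,$$

with $C_1$ independent of $C$. Choose $g_0$ such that $e^{(C_0+C_1)g}g^{-g/2}\le1/2$ for $g\ge g_0$. Then choose $C\ge C_0+1$ such that the hypothesis holds for all $j<g_0$. By (14), it then holds for all $j$. Therefore

$$w_g\le\Phi(g)e^{O(g)},\qquad\Sigma_g\le R_ge^{O(g)}.\tag{15}$$

Since $P(q,g)\le w_g$, this and Proposition 5.1(3) prove **Theorem B**.

By (12), (13), (15) and Proposition 5.1(2), the varieties that are not typical have weight at most $R_ge^{O(g)}$.

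Now let $(A,\lambda)$ be typical, with $\operatorname{Aut}(A,\lambda)\ne\{\pm1\}$. One of two cases occurs.

- Some automorphism $u$ of prime power order has $u^2\ne1$. Then $(uF)^2\ne F^2$. Since $F^2$ is the same integer for all typical varieties of dimension $g$, the twist is not typical. Lemma 6.2 applies.
- There is an involution $u\ne\pm1$. Then $(1+u)A$ and $(1-u)A$ are orthogonal and complementary, and their intersection is killed by $2$. So $(A,\lambda)$ is split.

Each case contributes weight at most $R_ge^{O(g)}$. Dividing by $P(q,g)$ proves **Theorem A**. ∎

**Proof of Corollary D.** For each $x\in\mathrm A_g(\mathbb F_q)$, the sum of $1/|\operatorname{Aut}|$ over the $\mathbb F_q$-models of $x$ is $1$ [KS, §10.7]. With Theorem A, this gives $|\mathrm A_g(\mathbb F_q)|\sim P(q,g)/2$.

If all models of $x$ have group $\{\pm1\}$, there are exactly two. Otherwise at most one model has that group, so at least half of the models are exceptions to Theorem A. This proves the assertion on twists.

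Finally, Theorem B gives $P(q_0,g)=o(P(q,g))$ for each proper subfield $\mathbb F_{q_0}$. ∎

## 7. Proof of Theorem C

By Theorem A, $P(q,g)$ is asymptotic to twice the mass of the typical ppavs. We compute that mass exactly.

**The field $\mathbb F_{p^2}$.** A variety with $F=\pm p$ is superspecial. For each sign, every superspecial ppav over $\overline{\mathbb F}_p$ has a unique model with that Frobenius, and all its automorphisms are defined on the model. The mass of the superspecial ppavs is $\prod_{k=1}^g\frac12|\zeta(1-2k)|(p^k+(-1)^k)$ [HI, Ek]. The two signs give the stated formula.

**The field $\mathbb F_p$.** All the $M_\ell(A)$, including the Dieudonné module, are now just lattices over $\mathbb Z[F]=\mathbb Z[\sqrt D]$. We first count the ppavs whose lattices are $\mathcal O_K$-stable.

For even $g$, there is one polarized isogeny class, and $V_\ell$ is a symplectic space over $K_\ell$. Its self-dual $\mathcal O_K$-lattices form one orbit, with hyperspecial stabilizer. The mass is $\prod_{k=1}^{g/2}\zeta_K(1-2k)/4$ [Pr, GHY].

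For odd $g$, fix an elliptic curve $E_0$ of trace zero with endomorphism ring $\mathcal O_K$. The functor $\operatorname{Hom}(E_0,-)$ identifies these ppavs with the positive definite unimodular hermitian $\mathcal O_K$-lattices of rank $g$. Let $t$ be the number of ramified primes. The genus of the standard lattice has mass $2^{1-t}\prod_{k=1}^g|L(1-k,\chi^k)|/2$ [HK].

There is one local unimodular class at each unramified prime. There are two at each ramified prime, distinguished by their determinants [Ja]. As $g$ is odd, scaling by a unit that is not a norm exchanges these two classes, so their stabilizers have the same volume. The product formula for determinants leaves $2^{t-1}$ genera of equal mass.

This proves the theorem when $D\not\equiv1\pmod4$, since then $\mathbb Z[F]=\mathcal O_K$.

**The factor at $2$.** Let $D\equiv1\pmod4$, so that $\mathbb Z[F]=\mathbb Z+2\mathcal O_K$. Put $k=\mathcal O_K/2$. For a self-dual $\mathbb Z_2[F]$-lattice $L$, put $L^+=\mathcal O_KL$ and $L^-=(L^+)^\vee$. Then $2L^+\subset L^-\subset L$.

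The quotient $J=L^+/L^-$ carries a nondegenerate $k$-valued form, symplectic for even $g$ and hermitian for odd $g$. The subspace $L/L^-$ has half the $\mathbb F_2$-dimension of $J$, generates $J$ over $k$, and is isotropic for the trace of the form. Note that $\ker\operatorname{Tr}_{k/\mathbb F_2}=\mathbb F_2$. So the lattices $L$ with a given $L^+$ correspond to the $\mathbb F_2$-structures on $J$ for which the form is $\mathbb F_2$-valued.

For each rank of the free $k$-module $J$, there is one isometry class of $L^+$, and its stabilizer is parahoric. The volume of a parahoric is proportional to its index over an Iwahori subgroup. Hence it is proportional to the odd part of the order of its reductive quotient.

Let $g=2n$, and let $J$ have rank $2r$. Put $v_r=\prod_{i=1}^r(4^i-1)(4^i-\varepsilon)$, so that $|\mathrm{Sp}_{2r}(k)|=4^{r^2}v_r$. Relative to the case $r=0$, the contribution to (10) is

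$$\frac{v_n}{v_rv_{n-r}}\cdot\frac{|\mathrm{Sp}_{2r}(k)|}{|\mathrm{Sp}_{2r}(\mathbb F_2)|}=\frac{v_n}{v_{n-r}}\cdot\frac{2^{r^2}}{\prod_{i=1}^r(4^i-1)}.$$

Let $g$ be odd, and let $J$ have rank $r$. Each $r$ is globally compatible with exactly one of the two classes at $p$. The resulting unitary groups are all isomorphic, by scaling the form. Put $u_r=\prod_{i=1}^r(2^i-\varepsilon^i)$, so that $|\mathrm U_r(k)|=2^{r(r-1)/2}u_r$. The number of invertible symmetric $r\times r$ matrices over $\mathbb F_2$ is $s_r=2^{r(r+1)/2}\prod_{i=1}^{\lceil r/2\rceil}(1-2^{1-2i})$ [Mac]. The relative contribution is

$$\frac{u_g}{u_ru_{g-r}}\cdot\frac{|\mathrm U_r(k)|\,s_r}{|\mathrm{GL}_r(\mathbb F_2)|}=\frac{u_g}{u_{g-r}}\prod_{1\le i\le r/2}(1-4^{-i})^{-1}.$$

In both cases, summing over $r$ gives $c_g$. ∎
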